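\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\title[Continuity of the phase transition of the FK model for $q<1$]{Continuity of the phase transition of the FK model for $q<1$ in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $q\in(0,1)$ and every $d\geq4$, the percolation probability of the random cluster model on $\bbZ^d$ is a continuous function of $p$. In particular, the translation-invariant FK measure has no infinite cluster at a critical point. We do not need to assume that there is only one such point.

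The proof rests on new inequalities for finite graphs. Although the FKG inequality fails for $q<1$, we show that every increasing function of the cluster of a vertex is positively correlated with the event that this cluster contains a given vertex. An extension of this inequality forces a large finite cluster to touch the dominant one along many edges. We bound the number of these edges from above using Wilson's algorithm. Dimension three is the borderline case of the argument and remains open.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}

The random cluster model, or FK model, assigns to a set of open edges of a finite graph a probability proportional to
\[p^{\#\text{open edges}}\,(1-p)^{\#\text{closed edges}}\,q^{\#\text{clusters}}.\]
It contains Bernoulli percolation ($q=1$) and represents the Ising and Potts models ($q=2,3,\dots$); see \cite{Grimmett}. On $\bbZ^d$ with $d\geq2$, all clusters are finite for small $p$ and there is an infinite cluster for large $p$. A basic question is whether the density of the infinite cluster varies continuously in between.

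For $q\geq1$ much is known. In the plane the transition is continuous if and only if $q\leq4$ \cite{DST,DGHMT}. In dimensions $d\geq3$, continuity for $q=2$ is proved in \cite{ADS}. For $q=1$, Kozma and Nitzan \cite{KN} reduced it to a correlation inequality, which was established in 2026 (see \cite{Gouere} for an exposition). A second proof for $q=1$ was given in \cite{New}, and Wu and Yang \cite{WuYang} extended it to $1<q<2$.

For $q<1$ the FKG inequality fails, and with it most of the tools of these works. In the plane, duality and the six-vertex model can be used instead. Glazman and Lammers \cite{GL} constructed a Gibbs measure without infinite cluster at the self-dual point, and convergence of the self-dual interface to SLE is obtained in \cite{OpenAI}. In higher dimensions even the existence of a single critical point is an open problem. Beffara, Faipeur and Oke \cite{BFO} narrowed the interval in which critical points can lie, by improving the stochastic comparisons with Bernoulli percolation. Such comparisons give no information on the nature of the transition.

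In this paper we prove that the transition is continuous for all $q\in(0,1)$ and all $d\geq4$. The argument uses no monotonicity in $p$, and it applies at every value of $p$.

\subsection{Definition of the model and inequalities on finite graphs}

Throughout the paper,
\[0<q<1\qquad\text{and}\qquad \lambda:=1-q.\]
Consider a finite graph without loops, with vertex set $V\cup\{g\}$, where $g\notin V$ is a distinguished vertex. Each edge $e$ has a parameter $p_e\in[0,1)$, and we put $w_e=p_e/(1-p_e)$. Let $\PP$ be the corresponding Bernoulli percolation and $\EE$ its expectation. We write $X$ for the cluster of $g$, and we call the other clusters \emph{islands}. The FK measure is
\[\phi(\omega)\ \propto\ \PP(\omega)\,q^{\#\text{islands of }\omega}.\]
We write $\phi[F;A]$ for the expectation of $F\one_A$.

A function $F$ of the configuration is \emph{admissible} if it is nonnegative, increasing, and determined by the set of open edges of $X$. For example, $\one_{\{y\in X\}}$ is admissible. For a nonempty set $T\subset V$, let $I_T$ be the event that $T$ is contained in a single island. On this event, we call that island $Y$.

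\begin{theorem}[Correlation inequalities]\label{thm:corr}
Let $F$ be admissible and let $v\in V$. Then
\begin{equation}\label{eq:harris}
\phi(v\in X)\,\phi[F]\leq\phi[F;\,v\in X].
\end{equation}
Moreover, for every nonempty $T\subset V$,
\begin{equation}\label{eq:key}
\phi(v\in X)\,\phi[F;\,I_T]\leq\phi[F;\,I_T,\,v\in X]+\frac1{1-q}\,\phi[F;\,I_T,\,v\in Y].
\end{equation}
\end{theorem}

\begin{remark}
Any vertex can play the role of $g$. Hence \eqref{eq:harris} gives
\[\phi(o\leftrightarrow x,\ o\leftrightarrow y)\geq\phi(o\leftrightarrow x)\,\phi(o\leftrightarrow y)\]
on every finite graph, an inequality which for $q\geq1$ follows from FKG. Inequality \eqref{eq:key} says that an island can lower the probability of $\{v\in X\}$ only in proportion to its own probability of containing $v$. It is essential for us that the first term on the right has coefficient exactly $1$.
\end{remark}

Our main example is the model with an external field $h\geq0$. Given a finite graph $G=(V,E)$, give the parameter $p$ to the edges of $E$, and join each vertex of $V$ to a new \emph{ghost} vertex $g$ by an edge with parameter $1-e^{-h}$. Call the resulting FK measure $\phi_{G,p,h}$. For $z\in V$, let $\ell(z)$ be the number of open edges that are pivotal for the event $\{z\in X\}$.

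\begin{theorem}[Number of pivotal edges]\label{thm:piv}
Let $G$ have maximal degree at most $\Delta$, and let $p\in(0,1)$ and $h\in(0,1]$. Then
\[\frac1{|V|}\sum_{z\in V}\phi_{G,p,h}[\ell(z)]\leq C\,h^{-2/3}\log^{1/3}(e/h),\]
where $C$ depends only on $q$ and on an upper bound for $\Delta p/(1-p)$.
\end{theorem}

This plays the role of the two-arm bounds of Aizenman, Kesten and Newman \cite{AKN} and Hutchcroft \cite{Hutchcroft} for Bernoulli percolation. The extension of those bounds to $q>1$ in \cite{WuYang} uses the sign of certain covariances, and for $q<1$ this sign is reversed. Our proof is of a different nature.

\subsection{The infinite-volume measure}

Let $d\geq2$, and let $\phi_{L,p,h}$ be the above measure on the torus $(\bbZ/L\bbZ)^d$. As $L\to\infty$, its marginal on the lattice edges converges to a measure $\phi_{p,h}$ on $\bbZ^d$. Moreover $\phi_p:=\phi_{p,0}$ is the only translation-invariant FK Gibbs measure with parameters $p$ and $q$. These facts follow quickly from known log-concavity results, as we show in Section \ref{sec:infinite}. Let $C_0$ be the cluster of the origin for the lattice edges, and define
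\[\theta(p)=\phi_p(|C_0|=\infty),\qquad \theta(p,h)=\lim_{L\to\infty}\phi_{L,p,h}(0\in X)\quad(h>0).\]
Since $\theta$ is not known to be monotone, there are two natural critical points,
\[p_c^-(q)=\inf\{p:\theta(p)>0\},\qquad p_c^+(q)=\sup\{p:\theta(p)=0\}.\]
The measure $\phi_p$ lies stochastically between the Bernoulli percolations with parameters $p$ and $p/(p+q(1-p))$, so $0<p_c^-(q)\leq p_c^+(q)<1$.

\subsection{Continuity of the phase transition}

Our main result is the following.

\begin{theorem}[Continuity]\label{thm:main}
Let $d\geq4$ and $0<q<1$. Then $\theta$ is continuous on $[0,1]$. In particular, $\phi_p$-almost surely there is no infinite cluster at $p=p_c^-(q)$, at $p=p_c^+(q)$, or at any other boundary point of $\{p:\theta(p)>0\}$ in $[0,1]$.
\end{theorem}

It is a consequence of a quantitative estimate, valid wherever the model percolates.

\begin{theorem}[Response to a small field]\label{thm:rate}
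Let $d\geq4$, $0<q<1$ and $0<\alpha<\frac13-\frac1d$. Let $p_0\in(0,1)$ satisfy $\theta(p_0)>0$. Then there is $C$ such that, for all $p$ in a neighborhood of $p_0$ and all $h>0$,
\[0\leq\theta(p,h)-\theta(p)\leq Ch^{\alpha}.\]
\end{theorem}

Here is the idea. In a field $h$, islands have volume at most of order $1/h$, and an island of volume $n$ has a boundary of size at least $n^{1-1/d}$. When $X$ has a density close to $\theta(p_0)$, we deduce from \eqref{eq:key} that the island is in direct contact with $X$ along $n^{1-1/d-o(1)}$ edges on average. These edges are pivotal, so Theorem \ref{thm:piv} allows only about $n^{2/3}$ of them. If $d\geq4$, large islands must therefore be polynomially rare.

The plan of opposing such contacts to a two-arm bound comes from \cite{New,WuYang}. There, contacts are found by repeatedly halving a segment. This requires a separation inequality with a constant close to $1$, whose proof in \cite{WuYang} uses FKG. The constant $1/(1-q)$ in \eqref{eq:key} is too large for halving. We cross the segment in many short steps instead, which costs little because the other coefficient in \eqref{eq:key} equals $1$.

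\begin{remark}
We do not prove that $p_c^-(q)=p_c^+(q)$. We also do not settle dimension three, where the exponents $1-1/d$ and $2/3$ coincide. See Section \ref{sec:open}.
\end{remark}

\bigskip
Section \ref{sec:polymer} presents the polymer expansion on which Theorem \ref{thm:corr} is based. Theorems \ref{thm:corr} and \ref{thm:piv} are proved in Section \ref{sec:finite}. Section \ref{sec:infinite} deals with the infinite-volume limit. Theorems \ref{thm:main} and \ref{thm:rate} are proved in Section \ref{sec:cont}.

\section{The polymer expansion of the model}\label{sec:polymer}

It is shown in \cite{OpenAI} that for $q<1$, the FK partition function in a field is that of a hard-core polymer gas with negative activities. The argument builds on the work of Jackson and Sokal \cite{JS} and of Scott and Sokal \cite{SS}, and it yields Lemma \ref{lem:series} below. We need an extension of this expansion, with a test function $F$ and a set of terminals $T$, so we give complete proofs.

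We write $s^A=\prod_{v\in A}s_v$, and similarly for products over edges. For $s\in[0,1]^V$, $W\subset V$ and $F$ admissible, put
\[Z_W[F](s)=\EE\Big[F\prod_{\substack{C\text{ island}\\ C\cap W=\emptyset}}(1-\lambda s^C)\Big],\qquad Z_W(s)=Z_W[1](s)>0.\]
Thus $Z_W[F]$ is obtained from $Z_\emptyset[F]$ by setting $s_v=0$ for all $v\in W$.

For $S\subset V$, let $F_S(\omega)$ be the value of $F$ after closing all edges of $\omega$ that touch $S$. Then $F_S$ is admissible, $F_S\leq F$, and $(F_S)_A=F_{S\cup A}$.

\begin{lemma}\label{lem:polymer}
There are numbers $a_T(S)\geq0$, indexed by $\emptyset\neq T\subset S\subset V$, such that for every admissible $F$ and every $s$,
\begin{equation}\label{eq:polymer}
\EE\Big[F\,\one_{I_T}\,s^Y\prod_{\substack{C\text{ island}\\ C\neq Y}}(1-\lambda s^C)\Big]=\sum_{S\supset T}a_T(S)\,s^S\,Z_S[F_S](s).
\end{equation}
\end{lemma}

\begin{proof}
Expanding the products amounts to selecting some of the islands. Let $A$ be their union, with $Y$ included in the case of \eqref{eq:polymer}. All edges leaving $A$ are then closed, so $F=F_A$, which depends only on the edges not touching $A$. Hence $Z_\emptyset[F](s)$ and the left side of \eqref{eq:polymer} are respectively equal to
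\begin{equation}\label{eq:expand}
\sum_{A\subset V}s^A\,\EE[F_A]\,N(A)\qquad\text{and}\qquad\sum_{A\supset T}s^A\,\EE[F_A]\,N_T(A),
\end{equation}
where
\begin{align*}
N(A)&=\sum_{R\subset E(A)}P(A,R)\,(-\lambda)^{k(A,R)},\\
N_T(A)&=\sum_{R\subset E(A)}P(A,R)\,(-\lambda)^{k(A,R)-1}\,\one_{\{R\text{ connects }T\}}.
\end{align*}
Here $E(A)$ is the set of edges inside $A$, and $k(A,R)$ is the number of components of $(A,R)$. The number $P(A,R)$ is the $\PP$-probability that $R$ is exactly the set of open edges touching $A$. With $u_v=\prod_{e\ni v}(1-p_e)$, we have
\[P(A,R)=u^A\,w^R\,(1+w)^{E(A)}=u^A\sum_{H:\,R\subset H\subset E(A)}w^H\,(1+w)^R.\]
Insert this in $N_T(A)$, and separate the component of $(A,H)$ that contains $T$, with vertex set $S$. This gives
\begin{equation}\label{eq:factor}
N_T(A)=\sum_{T\subset S\subset A}a_T(S)\,N(A\setminus S),\qquad a_T(S):=u^S\sum_{H}w^H\,\tau(H),
\end{equation}
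where $H$ runs over the connected subgraphs with vertex set $S$, and
\[\tau(H)=\sum_{R\subset H}(1+w)^R\,(-\lambda)^{k(S,R)-1}\,\one_{\{R\text{ connects }T\}}.\]
Together, \eqref{eq:expand} and \eqref{eq:factor} give \eqref{eq:polymer}.

It remains to show that $\tau(H)\geq0$ for every connected multigraph $H$ with a nonempty set of terminals. We use induction on the number of edges. Without edges, $\tau(H)=1$. Otherwise pick an edge $e$.
\begin{itemize}
\item If $e$ is not a bridge, then $\tau(H)=\tau(H-e)+(1+w_e)\tau(H/e)$, where $H/e=H-e$ for a loop.
\item If $e$ is a bridge with terminals on both sides, then $\tau(H)=(1+w_e)\tau(H/e)$.
\item If $e$ is a bridge with all terminals on one side, then $\tau(H)=(1+w_e-\lambda)\tau(H/e)$.
\end{itemize}
All graphs on the right are connected, and $\lambda<1$.
\end{proof}

Fix $v\notin W$. Isolating the island of $v$ and applying \eqref{eq:polymer} with $T=\{v\}$ and $s=0$ on $W$, we obtain the recursion
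\begin{equation}\label{eq:rec}
Z_W[F]=Z_{W\cup\{v\}}[F]-\lambda\sum_{S\ni v,\ S\cap W=\emptyset}a_{\{v\}}(S)\,s^S\,Z_{W\cup S}[F_S].
\end{equation}

The variables $s$ have a simple meaning. Add an edge with parameter $1-s_x$ from each $x\in V$ to $g$. Summing over the new edges gives each original island $C$ the weight $(1-s^C)+qs^C=1-\lambda s^C$. Let $m_v(s)$ be the FK probability that $v$ is not connected to $g$ in the enlarged graph. Then
\begin{equation}\label{eq:m}
m_v(s)=\frac{q}{Z_\emptyset(s)}\,\EE\Big[\one_{I_{\{v\}}}\,s^Y\prod_{C\neq Y}(1-\lambda s^C)\Big],\qquad\frac{Z_{\{v\}}(s)}{Z_\emptyset(s)}=1+\frac\lambda q\,m_v(s).
\end{equation}

\begin{lemma}\label{lem:series}
On $[0,1]^V$, the function $m_v(s)$ is the sum of a power series with nonnegative coefficients. In particular it is nondecreasing in $s$.
\end{lemma}

\begin{proof}
We show that $Z_{W\cup\{v\}}/Z_W$ is such a sum for all $W$ and $v\notin W$, by downward induction on $W$. By \eqref{eq:rec}, this ratio equals $1/(1-U)$, where
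\[U=\lambda\sum_{S\ni v,\ S\cap W=\emptyset}a_{\{v\}}(S)\,s^S\,\frac{Z_{W\cup S}}{Z_{W\cup\{v\}}}.\]
Each ratio in $U$ is a product of ratios covered by the induction hypothesis. Also $U<1$ on $[0,1]^V$, because the partition functions are positive. Now expand $1/(1-U)=\sum_jU^j$. The constant term is $1$, so the lemma follows from \eqref{eq:m}.
\end{proof}

\section{Inequalities for general finite graphs}\label{sec:finite}

\subsection{Correlation inequalities}

In this subsection, $Z_W[F]$ and $Z_W$ are evaluated at $s\equiv1$. We put $\phi_W[F]=Z_W[F]/Z_W$, so that $\phi_\emptyset=\phi$. Under $\phi_W$, the islands meeting $W$ receive no factor $q$. The cluster $X$ and the function $F$ keep their meaning in the original graph.

\begin{lemma}\label{lem:mono}
For every admissible $F$, the map $W\mapsto\phi_W[F]$ is nonincreasing.
\end{lemma}

\begin{proof}
We prove that $\phi_{W\cup\{v\}}[F]\leq\phi_W[F]$ for $v\notin W$, by downward induction on $W$. If $S\ni v$, then $F_S\leq F$ and the induction hypothesis give
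\[\phi_{W\cup S}[F_S]\leq\phi_{W\cup S}[F]\leq\phi_{W\cup\{v\}}[F].\]
Apply \eqref{eq:rec} first to $F$ and then to the constant $1$:
\[Z_W[F]\geq\phi_{W\cup\{v\}}[F]\Big(Z_{W\cup\{v\}}-\lambda\sum_Sa_{\{v\}}(S)\,Z_{W\cup S}\Big)=\phi_{W\cup\{v\}}[F]\,Z_W.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corr}]
The measure $\phi_{\{v\}}$ is $\phi$ reweighted by $1-\lambda\one_{\{v\in X\}}$. Hence \eqref{eq:harris} is equivalent to $\phi_{\{v\}}[F]\leq\phi[F]$, which holds by Lemma \ref{lem:mono}.

We turn to \eqref{eq:key}. Evaluate \eqref{eq:polymer} at $s\equiv1$ and at $s=\one_{V\setminus\{v\}}$. This gives
\begin{align}
\frac{Z_\emptyset}{q}\,\phi[F;I_T]&=\sum_{S\supset T}a_T(S)\,Z_S[F_S],\label{eq:one}\\
\frac{Z_\emptyset}{q}\,\phi\Big[F\Big(\one_{\{v\in X\}}+\frac1q\one_{\{v\notin X\cup Y\}}\Big);I_T\Big]&=\sum_{S\supset T,\ v\notin S}a_T(S)\,Z_{S\cup\{v\}}[F_S].\label{eq:two}
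\end{align}
For $v\notin S$, Lemma \ref{lem:mono} gives $Z_{S\cup\{v\}}[F_S]\leq(Z_{S\cup\{v\}}/Z_S)\,Z_S[F_S]$. By \eqref{eq:m} and Lemma \ref{lem:series},
\[\frac{Z_{S\cup\{v\}}}{Z_S}=1+\frac\lambda q\,m_v(\one_{V\setminus S})\leq1+\frac\lambda q\,\phi(v\notin X)=\frac{1-\lambda\,\phi(v\in X)}q.\]
Comparing \eqref{eq:one} and \eqref{eq:two} and multiplying by $q$, we obtain
\[\phi\big[F\,(1-\lambda\one_{\{v\in X\}}-\one_{\{v\in Y\}});I_T\big]\leq\big(1-\lambda\,\phi(v\in X)\big)\,\phi[F;I_T].\]
This rearranges to \eqref{eq:key}.
\end{proof}

\subsection{Pivotal edges}

We will see that the bridges of $X$ form, conditionally, a random spanning tree. The next lemma bounds the length of paths in such a tree. It is a version for general networks of Lawler's third-moment argument for loop-erased random walk \cite{Lawler}.

Let $\Gamma$ be a finite connected multigraph with conductances and a root $o$. Write $c(x,y)$ for the total conductance between $x$ and $y$, and $c(x)=\sum_{y\neq x}c(x,y)$. Let $\mathcal T$ be a spanning tree, chosen with probability proportional to the product of its conductances. The \emph{branches} of $\mathcal T$ are the components of $\mathcal T-o$. Give each $x\neq o$ a mass $\pi(x)\geq0$, and set
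\[\mathsf L=\mathbf E\Big[\sum_{z\neq o}\pi(z)\operatorname{dist}_{\mathcal T}(z,o)\Big],\qquad\mathsf B=\mathbf E\Big[\sum_{B\text{ branch}}\pi(B)^2\Big].\]

\begin{lemma}\label{lem:tree}
Suppose that $h>0$ and $c(x,o)\geq h\,\pi(x)$ for all $x\neq o$. Then
\[\mathsf L^3\leq\frac{\mathsf B}h\Big(\sum_{x\neq o}\sqrt{c(x)}\Big)^2.\]
\end{lemma}

\begin{proof}
Let $\eta$ be a self-avoiding path from $o$ to a vertex $x=x_\eta\neq o$, and let $\eta^-$ be $\eta$ without its last step. Let $P(\eta)$ be the probability that $\eta\subset\mathcal T$. Write $\mathbf P_z$ for the law of the random walk on $\Gamma$ started at $z$, and define
\begin{align*}
t(\eta)&=\sum_{z\neq o}\pi(z)\,\mathbf P_z(\text{the walk first meets }\eta\text{ at }x),\\
\beta(\eta)&=\sum_{z\neq o}\pi(z)\,\mathbf P_z(\text{the walk first meets }\eta\text{ at a vertex other than }o).
\end{align*}
For the path reduced to $o$, put $\beta=0$.

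By Wilson's algorithm \cite{Wilson}, given $\eta\subset\mathcal T$, the path of $\mathcal T$ from $z$ to $\eta$ is the loop-erasure of a random walk from $z$ stopped on $\eta$. So $t(\eta)$ is the conditional expected mass of $x$ and its descendants, and $\beta(\eta)$ is that of the branch of $x$. Let $\eta_z$ be the path of $\mathcal T$ from $o$ to $z$. Then $\mathsf B=\sum_z\pi(z)\mathbf E[\beta(\eta_z)]$. Writing both the length of $\eta_z$ and $\beta(\eta_z)$ as sums over the initial segments of $\eta_z$, we get
\[\mathsf L=\sum_\eta P(\eta)\,t(\eta),\qquad\mathsf B=\sum_\eta P(\eta)\,t(\eta)\,\big(\beta(\eta)-\beta(\eta^-)\big).\]
By the Markov property at the first visit to $x$,
\[\beta(\eta)-\beta(\eta^-)=t(\eta)\,\mathbf P_x(\text{the walk first meets }\eta^-\text{ at }o).\]
The last probability is at least the probability that the first return to $\eta$ is at $o$. By reversibility, this equals
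\[\frac1{c(x)}\sum_{z\neq o}c(o,z)\,\mathbf P_z(\text{the walk first meets }\eta\text{ at }x)\geq\frac{h\,t(\eta)}{c(x)}.\]
Therefore $\mathsf B\geq h\sum_\eta P(\eta)\,t(\eta)^3/c(x_\eta)$. H\"older's inequality gives
\[\mathsf L^3\leq\Big(\sum_\eta\frac{P(\eta)\,t(\eta)^3}{c(x_\eta)}\Big)\Big(\sum_\eta P(\eta)\sqrt{c(x_\eta)}\Big)^2.\]
To conclude, note that for each $x\neq o$ the numbers $P(\eta)$ with $x_\eta=x$ sum to $1$.
\end{proof}

We also need a simple bound on islands. Under $\phi_{G,p,h}$, given the edges of $E$, a cluster $C$ of these edges is an island with probability
\begin{equation}\label{eq:tail}
\frac{q\,e^{-h|C|}}{1-\lambda e^{-h|C|}}\leq e^{-h|C|}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:piv}]
Write $\phi=\phi_{G,p,h}$ and $K=\Delta p/(1-p)+2$. A ghost edge has weight $e^h-1\in[h,2]$. So the total weight of the edges at any vertex of $V$ is at most $K$.

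Condition on the islands, with their open edges, and on the set $\mathcal C$ of open edges of $X$ that lie on an open cycle. Cycles through $g$ are included. This determines the vertex set of $X$. Let $\Gamma$ be the graph induced on this set, with the edges of $\mathcal C$ contracted and loops removed. A configuration is compatible with the conditioning exactly when the other open edges of $X$ form a spanning tree of $\Gamma$. All these configurations have the same number of clusters. Hence the conditional law of the tree is that of $\mathcal T$, with conductances $w_e$.

Let $o$ be the vertex of $\Gamma$ containing $g$. For $x\neq o$, let $\pi(x)\geq1$ be the number of vertices contracted into $x$. The ghost edges give $c(x,o)\geq h\pi(x)$, and we have $c(x)\leq K\pi(x)$. The open pivotal edges for $\{z\in X\}$ are those on the path of $\mathcal T$ from $z$ to $o$. So $\mathsf L$ is the conditional expectation of $\sum_z\ell(z)$.

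For $z\in V$, let $B_z\subset V$ be the set of vertices in the branch containing $z$, with $B_z=\emptyset$ if there is no such branch. Then $\mathsf B$ is the conditional expectation of $\sum_z|B_z|$. Lemma \ref{lem:tree} and Jensen's inequality give
\begin{equation}\label{eq:LB}
\Big(\frac1{|V|}\sum_z\phi[\ell(z)]\Big)^3\leq\frac Kh\cdot\frac1{|V|}\sum_z\phi[|B_z|].
\end{equation}

A branch is attached to the rest of $X$ by a single open edge $e$. Closing $e$ turns the branch into an island and multiplies the weight of the configuration by $q/w_e$. If this island has $n$ vertices, the possible edges $e$ have total weight at most $Kn$. With \eqref{eq:tail}, this gives
\[\phi(|B_z|=n)\leq\frac{Kn}q\,e^{-hn}\qquad(n\geq1).\]
Using this bound for $n>4h^{-1}\log(e/h)$, we get $\phi[|B_z|]\leq Ch^{-1}\log(e/h)$. The theorem follows from \eqref{eq:LB}.
\end{proof}

\section{Passing to infinite volume}\label{sec:infinite}

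\subsection{Local statistics}

We use the following known concentration bound. Let $\nu$ be an FK measure with $q\leq1$ on a graph with $m$ edges. Let $f$ be a function that changes by at most $\sigma$ when one edge is flipped. Then, for an absolute constant $c_0>0$,
\begin{equation}\label{eq:conc}
\nu\big(|f-\nu[f]|\geq u\big)\leq2\exp\Big(-\frac{c_0u^2}{m\sigma^2}\Big).
\end{equation}
Indeed, Br\"and\'en and Huh \cite{BH} prove that $\sum_Aq^{-\operatorname{rank}(A)}x^Ax_0^{m-|A|}$ is strongly log-concave, and that polarization preserves this property. Polarizing in $x_0$ exhibits $\nu$ as a marginal of a strongly log-concave measure on the $m$-element subsets of a $2m$-element set. For such measures, Cryan, Guo and Mousa \cite{CGM} prove the bound \eqref{eq:conc} for functions that change by at most $2\sigma$ when one element is exchanged.

Let $\Lambda_r=[-r,r]^d\cap\bbZ^d$. For a local function $f$ of the lattice edges, let $f_r$ be the average of its translates by the vectors of $\Lambda_r$.

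\begin{lemma}\label{lem:local}
Let $p_0\in(0,1)$ and $h_0\geq0$, and let $f$ be a local function of the lattice edges. There is a number $a$ with the following property. For every $\varepsilon>0$ there are $c,\delta,r_1>0$ such that
\begin{equation}\label{eq:local}
\phi_{L,p,h}(|f_r-a|>\varepsilon)\leq e^{-cr^d}
\end{equation}
whenever $r_1\leq r\leq L/4$ and $|p-p_0|+|h-h_0|\leq\delta$. If $h_0=0$, the same bound holds for $r\geq r_1$ under every FK Gibbs measure with parameters $p_0$ and $q$.
\end{lemma}

\begin{proof}
Suppose that $f$ depends only on the edges in $\Lambda_k$. Let $\Lambda=\Lambda_{r+k}$, and let $a_r=\phi_{\Lambda,p_0,h_0}[f_r]$. By \eqref{eq:conc},
\[\phi_{\Lambda,p_0,h_0}(|f_r-a_r|>\varepsilon/2)\leq2e^{-2cr^d}\]
for some $c=c(f,\varepsilon)>0$.

A boundary condition changes the number of clusters by at most $|\partial\Lambda|$. Under $\phi_{\Lambda,p,h}$, the lattice edges have weight $(p/(1-p))^{|\omega|}\prod_C(1-\lambda e^{-h|C|})$. Near $(p_0,h_0)$, the logarithm of this weight is Lipschitz in $(p,h)$ with constant $O(r^d)$. So under each measure in the statement, the law of the lattice edges of $\Lambda$ has density at most $\exp(C(r^{d-1}+\delta r^d))$ with respect to their law under $\phi_{\Lambda,p_0,h_0}$. For small $\delta$ and large $r$, this proves \eqref{eq:local} with $a_r$ and $\varepsilon/2$ in place of $a$ and $\varepsilon$.

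By translation invariance of the torus, it follows that $|\phi_{L,p_0,h_0}[f]-a_r|\leq\varepsilon$ for all large $r$ and all $L\geq4r$. Since $\varepsilon$ is arbitrary, $(a_r)$ is a Cauchy sequence. We take $a$ to be its limit.
\end{proof}

Lemma \ref{lem:local} shows that the limit $\phi_{p,h}$ exists, depends continuously on $(p,h)\in(0,1)\times[0,\infty)$, and is ergodic. It also shows that every translation-invariant Gibbs measure equals $\phi_p$. Such a Gibbs measure exists by \cite[Section 4.4]{Grimmett}. Since $\phi_p$ has finite energy, it has at most one infinite cluster \cite{BK}.

Write $\theta_L(p,h)=\phi_{L,p,h}(0\in X)$. By \eqref{eq:tail}, for $h>0$,
\[\theta(p,h)=\lim_{L\to\infty}\theta_L(p,h)=\phi_{p,h}\Big[\frac{1-e^{-h|C_0|}}{1-\lambda e^{-h|C_0|}}\Big].\]
The integrand is a uniform limit of local functions. Hence $p\mapsto\theta(p,h)$ is continuous on $(0,1)$ for each $h>0$.

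\subsection{Removing the field}

Apply Section \ref{sec:polymer} to the torus with field $h$. Taking $s\equiv e^{-u}$ raises the field by $u$, so that
\begin{equation}\label{eq:shift}
1-\theta_L(p,h+u)=m_0(e^{-u}\one).
\end{equation}
By Lemma \ref{lem:series}, $\theta_L$ is nondecreasing in $h$. Differentiating the first formula of \eqref{eq:m} gives
\begin{equation}\label{eq:deriv}
q\,\frac{\partial m_0}{\partial s_x}(\one)=\phi_{L,p,h}(x\in C_0,\ 0\notin X)-\lambda\Cov(\one_{\{0\in X\}},\one_{\{x\in X\}})=:Q(x).
\end{equation}
The covariance is nonnegative by \eqref{eq:harris}. Summing over $x$, we get
\begin{equation}\label{eq:dh}
0\leq\frac{\partial\theta_L}{\partial h}(p,h)\leq\frac1q\,\chi_L(p,h),\qquad\text{where }\chi_L(p,h):=\phi_{L,p,h}[|C_0|;\,0\notin X].
\end{equation}

\begin{proposition}\label{prop:zero}
For every $p\in(0,1)$, $\theta(p,h)$ decreases to $\theta(p)$ as $h\downarrow0$. In particular $\theta$ is upper semicontinuous on $(0,1)$.
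\end{proposition}

\begin{proof}
We first bound the average of $Q$ over a box. As a function of $s_x$, $m_0$ is a ratio of two affine functions, with denominator $Z_\emptyset$. Since $Z_{\{x\}}\leq Z_\emptyset/q$,
\[Q(x)=q\,\frac{Z_{\{x\}}(\one)}{Z_\emptyset(\one)}\big(m_0(\one)-m_0(\one_{V\setminus\{x\}})\big)\leq m_0(\one)-m_0(\one_{V\setminus\{x\}}).\]
By Lemma \ref{lem:series}, $m_0(s)=\sum_\gamma c_\gamma s^\gamma$, where $\gamma$ runs over multi-indices and $c_\gamma\geq0$. The right side above is $\sum_\gamma c_\gamma\one_{\{\gamma_x\geq1\}}$. With $n=|\Lambda_r|$, we obtain from \eqref{eq:shift} that
\begin{equation}\label{eq:avQ}
\frac1n\sum_{x\in\Lambda_r}Q(x)\leq\sum_\gamma c_\gamma\min\Big(1,\frac{|\gamma|}n\Big)\leq2\big(\theta_L(p,h+1/n)-\theta_L(p,h)\big).
\end{equation}

Let $\theta_*=\lim_{h\downarrow0}\theta(p,h)$. Let $L\to\infty$ and then $h\downarrow0$, along subsequences such that the pair formed by the lattice configuration and the set $X\setminus\{g\}$ converges locally in law. The limit $(\omega,X)$ is translation invariant, and $\omega$ has law $\phi_p$. The set $X$ is a union of clusters of $\omega$. By \eqref{eq:tail}, it contains no finite cluster. If $\theta(p)=0$, then $X$ is empty and $\theta_*=0$.

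Otherwise $\omega$ has exactly one infinite cluster, whose density is $\theta(p)$. The set $X$ equals this cluster with some probability $u$, and is empty otherwise. Thus $\theta_*=u\,\theta(p)$. In the limit law, the averages over $x\in\Lambda_r$ of the probability and of the covariance in \eqref{eq:deriv} tend, as $r\to\infty$, to $(1-u)\theta(p)^2$ and $u(1-u)\theta(p)^2$ respectively. The event $\{x\in C_0,\,0\notin X\}$ is open, so its probability cannot increase in the local limit. Hence \eqref{eq:avQ} gives
\[(1-u)(1-\lambda u)\,\theta(p)^2\leq\lim_{n\to\infty}2\big(\theta(p,1/n)-\theta_*\big)=0.\]
So $u=1$ and $\theta_*=\theta(p)$. Finally, an infimum of continuous functions is upper semicontinuous.
\end{proof}

\section{Proof of continuity}\label{sec:cont}

\subsection{The mean size of an island}

The main step is the following bound. It holds as long as the density of $X$ is not much smaller than $\theta(p_0)$.

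\begin{proposition}\label{prop:chi}
Let $d\geq2$ and $\kappa>\frac23+\frac1d$. Let $p_0\in(0,1)$ satisfy $\theta_0:=\theta(p_0)>0$. There is $\delta>0$ such that
\[\chi_L(p,h)\leq h^{-\kappa}\]
whenever $|p-p_0|\leq\delta$, $0<h\leq\delta$, $L\geq1/h$ and $\theta_L(p,h)\geq\theta_0-\delta$.
\end{proposition}

\begin{proof}
We first fix the constants. Choose $\zeta\in(0,1/4)$ such that
\begin{equation}\label{eq:zeta}
\frac23+\frac{(1+\zeta)(1+2\zeta)}d<\kappa.
\end{equation}
Put $A=4/(\lambda\theta_0)$, and choose an integer $b$ with $b^\zeta\geq3A^{d+3}$. Then choose $\varepsilon\in(0,\theta_0/2)$ with $\theta_0+3\varepsilon\leq(1+1/b)(\theta_0-\varepsilon)$. We take $\delta\leq\varepsilon$, and decrease it finitely many times below.

Write $\phi=\phi_{L,p,h}$, $\vartheta=\theta_L(p,h)$ and $\chi=\chi_L(p,h)$. Note that $1/\vartheta\leq1/(\lambda\vartheta)\leq A/2$. Let $Y$ be the island containing $0$, with $Y=\emptyset$ if $0\in X$, so that $\chi=\phi[|Y|]$. Identify points of $\bbZ^d$ with their images in the torus, and define
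\[D(y)=\phi[|Y|;\,y\in X],\qquad M(r)=1+\max_{\|y\|_1\leq r}D(y).\]

Apply \eqref{eq:key} with $T=\{0,z\}$ and sum over $z$. The choices $F=1$ and $F=\one_{\{y\in X\}}$ give, for all $v$ and $y$,
\begin{align}
\vartheta\,\chi&\leq D(v)+\lambda^{-1}\phi[|Y|;\,v\in Y],\label{eq:start}\\
\vartheta\,D(y)&\leq\phi[|Y|;\,y\in X,\,v\in X]+\lambda^{-1}D(y-v).\label{eq:step}
\end{align}
For \eqref{eq:step} we used that $\phi[|Y|;\,v\in Y,\,y\in X]\leq D(y-v)$, by translation invariance.

\medskip\noindent\emph{Step 1: distance one.}
We have $D(0)=0$. By translation invariance,
\[\sum_{\|y\|_1=1}D(y)=\sum_x\sum_{\|y\|_1=1}\phi(x\in Y,\ x+y\in X).\]
This is the expected number of lattice edges between $Y$ and $X$. Opening such an edge makes it an open pivotal edge for $\{0\in X\}$, and multiplies the weight by $p/(q(1-p))$. So Theorem \ref{thm:piv} gives
\begin{equation}\label{eq:M1}
M(1)\leq1+\frac{q(1-p)}p\,\phi[\ell(0)]\leq Ch^{-2/3}\log^{1/3}(e/h).
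\end{equation}

\medskip\noindent\emph{Step 2: doubling the distance.}
If $\|y\|_1\leq2r$, there is $v$ with $\|v\|_1\leq r$ and $\|y-v\|_1\leq r$. The first term on the right of \eqref{eq:step} is at most $D(v)$. Hence, for every integer $r\geq1$,
\begin{equation}\label{eq:double}
M(2r)\leq A\,M(r).
\end{equation}

\medskip\noindent\emph{Step 3: the density of $X$.}
For a box $B$, let $\rho(B)=|X\cap B|/|B|$. Put $r_0=\lceil\log(1/h)\rceil$. We claim that, if $\delta$ is small enough,
\begin{equation}\label{eq:dens}
\phi\big[|Y|;\ \rho(B)>(1+1/b)\vartheta\big]\leq1
\end{equation}
for every translate $B$ of $\Lambda_r$ with $r_0\leq r\leq L/4$.

Choose $R$ with $\phi_{p_0}(|C_0|\geq R)\leq\theta_0+\varepsilon$. Apply Lemma \ref{lem:local} at $(p_0,0)$ to the local function $\one_{\{|C_0|\geq R\}}$. Outside an event of probability $e^{-cr^d}$, at most $(\theta_0+2\varepsilon)|B|$ vertices of $B$ lie in lattice clusters with at least $R$ vertices.

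The number of other vertices of $X\cap B$ is at most $R$ times the number of open ghost edges within distance $R$ of $B$. The ghost edges are dominated by independent Bernoulli variables with parameter $h/q$. So for small $\delta$, this number of vertices is at most $\varepsilon|B|$, again outside an event of probability $e^{-cr^d}$.

By the choice of $\varepsilon$, the event in \eqref{eq:dens} therefore has probability at most $2e^{-cr_0^d}$. Also $\phi[|Y|^2]\leq Ch^{-2}$ by \eqref{eq:tail}. Since $d\geq2$, the Cauchy--Schwarz inequality gives \eqref{eq:dens} for small $\delta$.

\medskip\noindent\emph{Step 4: multiplying the distance by $b$.}
We show that
\begin{equation}\label{eq:big}
M(br)\leq b^{1+\zeta}M(r)\qquad\text{for }r_0\leq r\leq L/4.
\end{equation}
Let $\|y\|_1\leq br$. Choose points $y=y_0,y_1,\dots,y_b=0$ with $\|y_i-y_{i+1}\|_1\leq r$. Let $B_i=y_i+\Lambda_r$, and let $D_i$ be the average of $D$ over $B_i$. Put $M'=M((2d+1)r)$. By \eqref{eq:double}, $M'\leq A^{d+1}M(r)$.

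Average \eqref{eq:step}, with its first point uniform in $B_i$ and $v$ uniform in $B_{i+1}$. Using \eqref{eq:dens}, we obtain
\[\vartheta D_i\leq\phi\big[|Y|\,\rho(B_i)\,\rho(B_{i+1})\big]+\frac{M'-1}\lambda\leq\Big(1+\frac1b\Big)\vartheta D_{i+1}+\frac{M'}\lambda.\]
Thus $D_i\leq(1+1/b)D_{i+1}+AM'/2$. Since $D_b\leq M'$ and $(1+1/b)^b\leq3$, iteration gives $D_0\leq3AbM'$. Finally, average \eqref{eq:step} over $v\in B_0$, with $y$ fixed:
\[1+D(y)\leq1+\frac A2\,(D_0+M')\leq3A^2bM'\leq3A^{d+3}b\,M(r).\]
By the choice of $b$, this proves \eqref{eq:big}.

We use \eqref{eq:M1}, then \eqref{eq:double} up to scale $r_0$, and \eqref{eq:big} from there on. Since $r_0$ is logarithmic in $1/h$, this gives
\begin{equation}\label{eq:Mr}
M(r)\leq C\,r^{1+\zeta}\,h^{-2/3}\log^C(e/h)\qquad\text{for }r_0\leq r\leq L/4,
\end{equation}
where $C$ does not depend on $p$, $h$, $L$ or $r$.

\medskip\noindent\emph{Step 5: the largest scale.}
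Let $r=\lceil h^{-(1+2\zeta)/d}\rceil$. For small $\delta$ we have $r_0\leq dr\leq L/4$. By \eqref{eq:tail}, we also have $\phi[|Y|^2]\leq h^{-1-\zeta}\chi+1$. Average \eqref{eq:start} over $v\in\Lambda_r$:
\[\vartheta\chi\leq M(dr)+\frac{\phi[|Y|^2]}{\lambda|\Lambda_r|}\leq M(dr)+\frac{h^\zeta\chi+1}\lambda.\]
For small $\delta$, $h^\zeta/\lambda\leq\vartheta/2$, and so $\chi\leq CM(dr)$. By \eqref{eq:Mr} and \eqref{eq:zeta}, this is at most $h^{-\kappa}$ once $\delta$ is small enough.
\end{proof}

\subsection{Lowering the field}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The lower bound is Proposition \ref{prop:zero}. For the upper bound, apply Proposition \ref{prop:chi} with $\kappa=1-\alpha$, and let $\delta$ be as given there. Choose $h_0\in(0,\delta]$ with $h_0^\alpha/(q\alpha)\leq\delta/4$.

We have $\theta(p_0,h_0)\geq\theta_0$, and $p\mapsto\theta(p,h_0)$ is continuous. So there is a neighborhood $U\subset[p_0-\delta,p_0+\delta]$ of $p_0$ on which $\theta(p,h_0)>\theta_0-\delta/4$.

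Fix $p\in U$ and $h_1\in(0,h_0)$. Let $L\geq1/h_1$ be so large that $\theta_L(p,h_0)>\theta_0-\delta/4$. By \eqref{eq:dh} and Proposition \ref{prop:chi},
\begin{equation}\label{eq:ode}
\frac{\partial\theta_L}{\partial h}(p,h)\leq\frac1q\,h^{\alpha-1}
\end{equation}
at every $h\in[h_1,h_0]$ for which $\theta_L(p,h)\geq\theta_0-\delta$.

Now decrease $h$ from $h_0$. As long as \eqref{eq:ode} applies, $\theta_L(p,h)$ has dropped by at most $h_0^\alpha/(q\alpha)\leq\delta/4$, so it stays above $\theta_0-\delta/2$. As $\theta_L$ is continuous in $h$, it never reaches $\theta_0-\delta$. Hence \eqref{eq:ode} holds on all of $[h_1,h_0]$.

Integrate \eqref{eq:ode}, let $L\to\infty$, and then let $h_1\downarrow0$ using Proposition \ref{prop:zero}. We obtain
\[\theta(p,h)-\theta(p)\leq\frac{h^\alpha}{q\alpha}\qquad\text{for all }p\in U\text{ and }0<h\leq h_0.\]
For $h>h_0$, the claim holds with $C=h_0^{-\alpha}$.
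\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $p_0\in(0,1)$. If $\theta(p_0)=0$, continuity at $p_0$ follows from upper semicontinuity (Proposition \ref{prop:zero}). If $\theta(p_0)>0$, Theorem \ref{thm:rate} shows that near $p_0$, $\theta$ is the uniform limit of the continuous functions $\theta(\cdot,h)$.

By comparison with Bernoulli percolation, $\theta$ vanishes near $p=0$ and tends to $1$ as $p\to1$. So $\theta$ is continuous on $[0,1]$. Therefore it vanishes on the boundary of $\{p:\theta(p)>0\}$, which contains $p_c^-(q)$ and $p_c^+(q)$.
\end{proof}

\section{Open problems}\label{sec:open}

The assumption $d\geq4$ is used only through the inequality $\frac23+\frac1d<1$. If the exponent $2/3$ in Theorem \ref{thm:piv} could be lowered by any amount on three-dimensional tori, locally uniformly in $p$, then Section \ref{sec:cont} would give continuity on $\bbZ^3$.

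\begin{question}
Is $\theta$ continuous on $\bbZ^3$ for all $q\in(0,1)$?
\end{question}

Theorem \ref{thm:main} shows that the set of parameters at which the model percolates is open. It does not exclude that this set has several components. Theorem \ref{thm:corr} compares a cluster with single vertices rather than with edges, and it gives no monotonicity in $p$.

\begin{question}
Is $p_c^-(q)=p_c^+(q)$ on $\bbZ^d$ for every $d\geq3$ and every $q\in(0,1)$? Do connection probabilities decay exponentially for all $p<p_c^-(q)$?
\end{question}

Finally, the exponent in Theorem \ref{thm:rate} should be far from optimal. One expects $\theta(p,h)-\theta(p)$ to be of order $h$ wherever the model percolates.

\begin{question}
If $\theta(p)>0$, does $\phi_p(n\leq|C_0|<\infty)$ decay like $\exp(-cn^{1-1/d})$?
\end{question}

\end{document}
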